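# A power saving in the equidistribution of roots of cubic congruences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hooley proved in 1964 that the roots of an irreducible polynomial congruence are equidistributed, with a logarithmic rate. We obtain a power saving for every irreducible cubic $f$. We deduce that $f(n)$ has a prime factor exceeding $n^{1+1/600}$ for a positive proportion of $n$. In degree two, the same method lowers the exponent $1/6$ for sums of half-integral weight Kloosterman sums in Kohnen's plus space, with indices of opposite sign, to $4/25$.

## 1. Introduction

### Previous results

Write $e(t)=e^{2\pi it}$. For an irreducible $f\in\mathbb Z[X]$ of degree at least two, put
$$\varrho_h(m)=\sum_{\substack{\nu \bmod m\\ f(\nu)\equiv0\ (m)}}e(h\nu/m),\qquad \varrho=\varrho_0 .$$
For quadratic $f$ and fixed $h\ne0$, Hooley [H1] proved $\sum_{m\le x}\varrho_h(m)\ll x^{3/4+\varepsilon}$. Bykovskii [By] obtained the exponent $2/3$ for negative discriminants.

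In higher degree, Hooley [H2] saved a small power of $\log x$. Kowalski and Soundararajan [KS] showed that this saving comes from the Chinese remainder theorem alone. To my knowledge, no power saving has been proved for any irreducible polynomial of degree at least three. Welsh [W1, W2] discusses this problem for cubics, and the obstacles to a spectral approach.

A related problem concerns the largest prime factor $P^+(f(n))$. Assuming his Hypothesis R\*, Hooley [H4] showed that $P^+(n^3+2)>n^{1+c}$ infinitely often, with $c=1/30$. Unconditionally, Heath-Brown [HB] obtained $c=10^{-303}$ and Irving [Ir] obtained $c=10^{-52}$. Ermoshin [Er] treated all monic irreducible cubics, with an unspecified $c$ depending on $f$.

### New results

**Theorem 1.** *Let $f\in\mathbb Z[X]$ be an irreducible cubic. Uniformly for $1\le|h|\le x^{1/2}$, $r\ge1$ and $a\in\mathbb Z$,*
$$\sum_{\substack{m\le x\\ m\equiv a\ (r)}}\varrho_h(m)\ll_{f,\varepsilon} r^{1/8}x^{1-1/264+\varepsilon}.$$

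By the Erdős–Turán inequality it follows that, uniformly for intervals $J\subset[0,1)$,
$$\#\{(m,\nu): m\le x,\ m\mid f(\nu),\ \nu/m\in J\}=|J|\sum_{m\le x}\varrho(m)+O(x^{1-1/264+\varepsilon}).$$

**Theorem 2.** *Let $f\in\mathbb Z[X]$ be an irreducible cubic. For large $N$, there are $\gg N$ positive integers $n\le N$ with $P^+(f(n))>N^{1+1/600}$.*

For $m,n\equiv0,1 \pmod 4$ and $4\mid c$, the plus-space Kloosterman sum of weight $1/2$ is
$$S^+(m,n,c)=e(-\tfrac18)\,(1+\mathbf 1_{4\| c})\sum_{\substack{d\bmod c\\(d,c)=1}}\Big(\frac cd\Big)\epsilon_d\,e\Big(\frac{m\bar d+nd}c\Big),$$
where $\epsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3 \pmod 4$.

**Theorem 3.** *For $m>0>n$ with $m,n\equiv0,1\pmod4$,*
$$\sum_{4\mid c\le x}\frac{S^+(m,n,c)}c\ll_{m,n,\varepsilon}x^{4/25+\varepsilon}.$$

The previous exponent was $1/6=4/25+1/150$. It is due to Kuznetsov [Ku] for the classical sums and to Goldfeld and Sarnak [GS] for general multipliers. Later work [AD, Su, GSu] made the dependence on $m,n$ uniform or explicit, but kept this exponent. Theorem 3 does not cover the classical sums. None of our exponents is optimized.

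### Method

González and Sun [GSu], following Andersen and Duke, estimate Weyl sums over quadratic roots by converting them into Kloosterman sums through Kohnen's identity. We make such a conversion in degree three. Roots are parametrized by vectors $v\in\mathbb Z^3$, and along any lattice line the Weyl sum becomes an incomplete Kloosterman sum (Lemma 7). For one coordinate direction, identities of this kind appear in [H4, HB, Er].

The length of this Kloosterman sum is about the cube root of its modulus. Heath-Brown's $q$-analogue of van der Corput's method handles that length if the modulus factors suitably. For this reason, the arguments of [HB, Er] are restricted to a subset of the roots.

The new point is that **the modulus depends on the direction of the line, and we may average over directions**. For almost every $v$, the number of pairs consisting of a direction and a suitable divisor of the corresponding modulus is close to its mean. The full Weyl sum is therefore close to an average of Kloosterman sums with factorable moduli.

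This use of a variance estimate is in the spirit of Jutila's circle method [Ju]. The dissection in §6 is in the spirit of Iwaniec and Mozzochi [IM].

**Notation.** Constants may depend on $\varepsilon$ and on the fixed polynomial or form. When a large parameter $\Delta$ is present, $U\lesssim V$ means $U\ll_\varepsilon\Delta^\varepsilon V$ for every $\varepsilon>0$. Put
$$\mathcal K_q(a;k)=\begin{cases}e(a\bar k/q)&\text{if }(k,q)=1,\\0&\text{otherwise.}\end{cases}$$

## 2. Two lemmas

**Lemma 4.** *Let $\mathcal V,\mathcal W$ be finite nonempty sets with $|\mathcal V|\le V$, and let $\sigma>0$. Suppose that the functions $\lambda_w:\mathcal V\to\mathbb R$, for $w\in\mathcal W$, satisfy*
$$\sum_{\mathcal V}(\lambda_w-\sigma)^2\le CV,\qquad \Big|\sum_{\mathcal V}(\lambda_w-\sigma)(\lambda_{w'}-\sigma)\Big|\le \frac{CV}{|\mathcal W|}\quad(w\ne w').$$
*Then every $\Phi:\mathcal V\to\mathbb C$ with $|\Phi|\le1$ satisfies*
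$$\sigma\Big|\sum_{\mathcal V}\Phi\Big|\le\max_w\Big|\sum_{\mathcal V}\lambda_w\Phi\Big|+V\sqrt{2C/|\mathcal W|}.$$

*Proof.* The average $\lambda$ of the $\lambda_w$ satisfies $\sum(\lambda-\sigma)^2\le2CV/|\mathcal W|$. Apply Cauchy's inequality to $\sum(\lambda-\sigma)\Phi$. ∎

The next lemma is a variant of [HB, Theorem 2] that allows an arbitrary periodic factor.

**Lemma 5.** *Let $\ell\in\{1,2\}$. Let $q=q_0p_1\cdots p_\ell$ be squarefree, with the $p_i$ prime, and let $(a,q)=1$. Let $F$ have period $R$ and $|F|\le1$. Suppose that $1\le H\le p_i\le L/H$ for each $i$. Then, for every interval $I$ of length at most $L$,*
$$\sum_{k\in I}F(k)\mathcal K_q(a;k)\ll q^\varepsilon L\Big(\frac1H+\frac{\sqrt{Rq_0}}L+\sqrt{\frac R{q_0}}\Big)^{2^{-\ell}}.$$

*Proof.* We may assume that $H$ is an integer. Factor $\mathcal K_q$ by the Chinese remainder theorem. Redefine the factor modulo $p_i$ to be $1$ when $p_i\mid k$. This changes the sum by $O(L/H)$ and makes that factor unimodular.

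If $|z_k|\le1$, $z$ is supported on $I$, and $Hp\le L$, then van der Corput's inequality gives
$$\Big|\frac1L\sum_kz_k\Big|^2\ll\frac1H+\frac1H\sum_{1\le n\le H}\Big|\frac1L\sum_kz_{k+np}\overline{z_k}\Big|.$$
Apply this successively with $p=p_1,\dots,p_\ell$. The factors modulo the $p_i$ cancel. The $2^\ell$-th power of the normalized sum is then $\ll H^{-1}$ plus the average, over $1\le n_i\le H$, of
$$\frac1L\Big|\sum_{k\in I'}\widetilde F(k)\,e\big(a'\Psi(k)/q_0\big)\Big|,\qquad \Psi(k)=\sum_{S\subset\{1,\dots,\ell\}}(-1)^{|S|}\,\overline{k+\textstyle\sum_{i\in S}n_ip_i}. \tag{1}$$
Here $I'\subset I$ is an interval, $(a',q_0)=1$, and $\widetilde F$ has period $R$ and is bounded by $1$. Terms in which an inverse modulo $q_0$ is undefined are omitted.

Let $p\mid q_0$ and $p\nmid 2n_1\cdots n_\ell$. Modulo $p$, the rational function $\Psi$ has at most four poles, all simple. It does have a pole at $0$, with residue $1$ or $2$. By Weil's bound, the complete sum modulo $p$, twisted by any additive character, is $O(\sqrt p)$.

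Use the trivial bound at the other primes and complete the sum. Uniformly for real $\vartheta$, we get
$$\sum_{k\in I'}e\big(\vartheta k+a'\Psi(k)/q_0\big)\ll q^\varepsilon(n_1\cdots n_\ell,q_0)^{1/2}\big(Lq_0^{-1/2}+q_0^{1/2}\big).$$
By Parseval's identity, the Fourier coefficients of $\widetilde F$ have absolute sum at most $\sqrt R$. The gcd factor has average $O(q^\varepsilon)$. Inserting these bounds in (1) proves the lemma. ∎

## 3. From cubic roots to Kloosterman sums

In this section $f$ is a monic irreducible cubic. Let $M$ be an integer $3\times3$ matrix with characteristic polynomial $f$, so that $K=\mathbb Q[M]$ is a cubic field. For a column vector $v$ and a row vector $\rho$, put
$$m(v)=\det(v,Mv,M^2v),\qquad m^*(\rho)=\det\begin{pmatrix}\rho\\ \rho M\\ \rho M^2\end{pmatrix}.$$
After identifying $\mathbb Q^3$ with $K$, each of these is a nonzero rational multiple of the norm form. So neither vanishes at a nonzero rational vector, and both split into linear factors over $\mathbb C$. The divisor bound for ideals and Dirichlet's unit theorem give
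$$\#\{\rho\in\mathbb Z^3:|\rho|\le T,\ m^*(\rho)=n\}\ll T^\varepsilon\qquad(T\ge 1,\ n\neq0).\tag{2}$$

Call $v\in\mathbb Z^3$ *admissible* if $v\times Mv$ is primitive. This means that $\det(v,Mv,u)=1$ for some $u\in\mathbb Z^3$. In the basis $(v,Mv,u)$, the matrix $M$ becomes
$$\begin{pmatrix}0&\alpha&\gamma\\1&\beta&\delta\\0&m&\nu\end{pmatrix},\qquad m=m(v),\quad \nu=\det(v,Mv,Mu).\tag{3}$$
Hence
$$f(X)=(X-\nu)(X^2-\beta X-\alpha)-m(\delta X+\gamma).\tag{4}$$
Replacing $u$ by $u+Mv$ increases $\nu$ by $m$. Replacing $u$ by $u+v$ fixes $\nu$ and increases $\delta$ by $1$. Thus $v$ determines a root $\nu(v)$ of $f$ modulo $m(v)$. Define
$$\Phi_h(v)=\begin{cases}e\big(h\nu(v)/m(v)\big)&\text{if $v$ is admissible},\\0&\text{otherwise.}\end{cases}$$

We will use the following observation twice.

**(∗)** *Given $R\ge1$, the vectors $u$ can be chosen so that $u\bmod R$ depends only on $v\bmod R$.*

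Indeed, for each class modulo $R$ that contains an admissible vector, fix $u_0$ with $\det(v,Mv,u_0)\equiv1\pmod R$. If $v$ is in this class and $\det(v,Mv,u_1)=1$, take $u=u_0+(1-\det(v,Mv,u_0))u_1$.

By the Latimer–MacDuffee theorem, the matrices $M$ form finitely many $GL_3(\mathbb Z)$-conjugacy classes. These are also the $SL_3(\mathbb Z)$-classes, since $\det(-I)=-1$. Fix representatives, and let $U_M$ be the centralizer of $M$ in $SL_3(\mathbb Z)$.

**Lemma 6.** *The map $(M,v)\mapsto(m(v),\nu(v))$ induces a bijection between*

- *pairs consisting of a representative $M$ and a $U_M$-orbit of admissible vectors with $m(v)>0$, and*
- *pairs $(m,\nu\bmod m)$ with $m>0$ and $m\mid f(\nu)$.*

*Proof.* Suppose $m\mid f(\nu)$ and $0\le\nu<m$. By (4), exactly one matrix $M_{m,\nu}$ of the shape (3) has $\delta=0$ and characteristic polynomial $f$, and it is integral.

By the changes of $u$ described above, $v$ maps to $(m,\nu)$ exactly when it is the first column of some $g\in SL_3(\mathbb Z)$ with $g^{-1}Mg=M_{m,\nu}$. Such $g$ exist for exactly one representative $M$, and they form one coset $U_Mg$. ∎

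The next lemma plays the role of Kohnen's identity.

**Lemma 7.** *Let $v_0,w\in\mathbb Z^3$ be linearly independent, and let $h\ne0$. Put*
$$v_k=v_0+kw,\quad \rho=(v_0\times w)^{T},\quad q=m^*(\rho),\quad s=\rho Mw,\quad t_k=\rho Mv_k=t_0+ks .$$
*Let $q_*$ be the product of the primes $p\,\|\,q$ with $p\nmid hs$, and let $R=|q|/q_*$.*

*There are integers $a,c$ with $(a,q_*)=1$, and a function $F$ of period $R$ with $|F|\le1$, such that whenever $t_k\ne0$,*
$$\Phi_h(v_k)=F(k)\,\mathcal K_{q_*}(a;k+c)+O\Big(\frac{|h|}{|t_k|}\Big(\frac{s^2}{|q|}+\frac{|v_k|^2|w|}{|m(v_k)|}\Big)\Big).$$

*Proof.* Suppose that $v=v_k$ is admissible, and write $t=t_k$. The row $\rho$ is the linear form $\det(v,w,\cdot)$, so $q,s,t$ may be computed in the basis $(v,Mv,u)$. In this basis
$$w=(\kappa,\mu,-t)^T,\qquad \rho=(0,t,\mu)$$
for some integers $\kappa,\mu$. Modulo $t$, formula (3) gives
$$\rho\equiv\mu(0,0,1),\qquad \rho M\equiv\mu(0,m,\nu),\qquad \rho M^2\equiv\mu(m,*,*).$$
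Therefore $q\equiv-m^2\mu^3$ and $s\equiv m\mu^2$ modulo $t$.

These are congruences between integer polynomials in $\kappa,\mu,t$ and the entries of (3). All of those quantities are integer polynomials in the coordinates of $v,u,w$. Consequently
$$q\mu+s^2=jt,\tag{5}$$
where $j$ is a fixed integer polynomial in the coordinates of $v,u,w$. Since $\det(v,Mv,Mw)=m\mu-\nu t$, we obtain, for $t\neq0$,
$$\frac\nu m=\frac jq-\frac{s^2}{qt}-\frac{\det(v,Mv,Mw)}{mt}.\tag{6}$$

We claim that $v_k$ is admissible if and only if

(a) $(t_k,q_*)=1$, and

(b) no prime factor of $R$ divides the vector $v_k\times Mv_k$.

If $v_k$ is admissible, then (b) is clear, and (a) follows from (5) because $(s,q_*)=1$. Conversely, suppose that a prime $p$ divides $v_k\times Mv_k$. Modulo $p$, either $v_k\equiv0$, in which case $\rho\equiv0$, or $v_k$ is an eigenvector of $M$, in which case $\rho$, $\rho M$ and $\rho M^2$ all annihilate it. In both cases $p\mid q$ and $p\mid t_k$, so (a) or (b) fails. This proves the claim.

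Now write
$$e(hj/q)=e(\pm hj\overline{q_*}/R)\,e(\pm hj\overline R/q_*),$$
where $\pm$ is the sign of $q$. Choose $u$ as in (∗). Then the first factor depends only on $k\bmod R$, as does condition (b). Let $F$ equal this factor on the classes of $k$ that contain an admissible $v_k$, and let $F=0$ on the other classes.

By (5), $j\equiv s\,\overline{(k+t_0\bar s)}\pmod{q_*}$. So the second factor, together with condition (a), equals $\mathcal K_{q_*}(\pm hs\overline R;\,k+t_0\bar s)$. The error term comes from (6). ∎

## 4. Proof of Theorem 1

Fix $M$ as in §3. Let $\Delta$ be a large integer, and put
$$A=\Delta^{88},\qquad B=\Delta^2,\qquad D=\Delta^{106}.$$

**Proposition 8.** *Let $W:\mathbb Z^3\to[0,1]$ be supported on vectors with $|v|_\infty\le A$ and $m(v)\gg A^3$. Suppose that $W$ has total variation $O(1)$ along every line. Let $\chi$ be a function on $(\mathbb Z/r\mathbb Z)^3$ with $|\chi|\le1$. Then, for $1\le|h|\le A^{7/4}$,*
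$$\sum_vW(v)\chi(v)\Phi_h(v)\lesssim r^{1/8}A^3/\Delta .$$

Write $v=(x_1,x_2,z)^T$. Vectors with $z=0$ contribute $O(A^2)$. So we may restrict to
$$\mathcal V=\{v\in\mathbb Z^3:|v|_\infty\le A,\ z\ne0\}.$$

### 4.1. Directions and weights

We use the directions $w=(1,b,0)^T$ with $B<b\le2B$. The lines in direction $w$ that meet $\mathcal V$ are indexed by pairs $(y,z)$, where
$$y=bx_1-x_2,\qquad |y|\le3AB,\qquad 0<|z|\le A .$$
There are $O(A^2B)$ such lines, and each has $O(A/B)$ points in $\mathcal V$. The modulus in Lemma 7 is
$$q=G_b(y,z):=m^*(-bz,z,y)\ll(AB)^3 .$$

The binary cubic form $G_b$ has no nontrivial rational zero, so it is irreducible. The factorization of $m^*$ gives
$$G_b(y,z)=c_0\prod_{i=1}^3(y-\vartheta_iz),\qquad c_0=m^*(0,0,1)\neq0,\qquad\vartheta_i\ll B.\tag{7}$$
In particular, $G_b$ has bounded content and nonzero discriminant $O(B^6)$.

Let $\mathcal D$ be the set of products $d=p_1p_2$ of primes satisfying
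$$\Delta^{53}<p_1\le2\Delta^{53}<p_2\le4\Delta^{53},$$
modulo each of which $f$ has a root. Then $d\asymp D$. By the prime ideal theorem,
$$(\log\Delta)^{-2}\ll\sigma:=\sum_{d\in\mathcal D}\frac1d\ll1 .$$

Modulo such a prime $p$, the matrix $M$ has an eigenvector. Some row $(-bz,z,y)\not\equiv0$ annihilates it, and then $p\mid G_b(y,z)$. Since $p\nmid c_0$, we have $p\nmid z$. So for each $b$ and $d$ we can fix $\omega_{b,d}$ with $d\mid G_b(\omega_{b,d},1)$. Define
$$\lambda_b(y,z)=\#\{d\in\mathcal D:\ y\equiv\omega_{b,d}z\pmod d\}.$$
We also regard $\lambda_b$ as a function on $\mathcal V$, constant on each line in direction $w$. Every $d$ counted divides $G_b(y,z)\neq0$, so $\lambda_b\lesssim1$.

### 4.2. The covariance

**Lemma 9.** *If $b\ne b'$, then $\sum_{\mathcal V}(\lambda_b-\sigma)(\lambda_{b'}-\sigma)\lesssim A^3/B$.*

*Proof.* Split the integer points of the square $|x_1|,|x_2|\le A$ into $O(AB)$ segments in direction $(1,b')$. On each segment, $\lambda_{b'}$ depends only on $z$. Also $bx_1-x_2=y_0+ck$ there, where $c=b-b'$ and $k$ runs over an interval $I$.

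Since $AB\cdot DA^{3/4}=A^3/B$, it suffices to prove
$$\sum_{|z|\le A}\Big|\sum_{k\in I}\big(\lambda_b(y_0+ck,z)-\sigma\big)\Big|\lesssim DA^{3/4}.\tag{8}$$

Every $d\in\mathcal D$ is odd and coprime to $c$. Detect the congruence $k\equiv\bar c(\omega_{b,d}z-y_0)\pmod d$ with additive characters. The inner sum in (8) becomes
$$\sum_{0<|n|\ll D}\ \sum_{d\in\mathcal D}\gamma_{n,d}\,e(z\nu_{n,d}/d),\qquad \nu_{n,d}\equiv n\bar c\,\omega_{b,d}\pmod d .$$
The coefficients $\gamma_{n,d}$ are independent of $z$, vanish for $|n|>d/2$, and satisfy $|\gamma_{n,d}|\le1/|n|$.

Fix $n$. We claim that for every real $\xi$,
$$\#\{d\in\mathcal D:\ \|\nu_{n,d}/d-\xi\|\le1/A\}\lesssim DA^{-1/2}.\tag{9}$$
By Dirichlet's theorem, choose $1\le l\le A^{1/2}$ with $\|l\xi\|\le A^{-1/2}$. For each $d$ counted in (9), there is an integer $i\ll DA^{-1/2}$ with $l\nu_{n,d}\equiv i\pmod d$. Then $d$ divides $G_b(ci,ln)$, which is nonzero because $ln\ne0$. Summing the divisor bound over $i$ proves (9).

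Expanding the square and using (9), we get
$$\sum_{|z|\le A}\Big|\sum_d\gamma_{n,d}\,e\Big(\frac{z\nu_{n,d}}d\Big)\Big|^2\ll\frac1{n^2}\sum_{d,d'}\min\Big(A,\Big\|\frac{\nu_{n,d}}d-\frac{\nu_{n,d'}}{d'}\Big\|^{-1}\Big)\lesssim\frac{D^2A^{1/2}}{n^2}.$$
Cauchy's inequality in $z$, followed by summation over $n$, gives (8). ∎

Apply Lemma 4, noting that there are $B=\Delta^2$ directions. Proposition 8 is reduced to proving, for each $b$, that
$$\sum_{\mathcal V}\lambda_bW\chi\Phi_h\lesssim r^{1/8}A^3/\Delta.\tag{10}$$

### 4.3. Bad lines

Fix $b$. In the notation of Lemma 7, call a line *good* if $|q|\ge A^3$ and $R\le\Delta^{20}$. Otherwise call it *bad*.

**Lemma 10.** *The number of bad lines is $\lesssim A^2B/\Delta$.*

*Proof.* If $|q|<A^3$, then by (7) the integer $y$ lies within $A$ of some $\vartheta_iz$. This accounts for $O(A^2)$ lines. There are $O(A^2B/\Delta)$ lines with $\gcd(y,z)>\Delta$.

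It remains to show that, for each $g\le\Delta$, there are $\lesssim A^2B/\Delta^2$ lines with $\gcd(y,z)=g$ and $R>\Delta^{20}$. Write $(y,z)=g(y',z')$ and $q'=G_b(y',z')$, so that $q=g^3q'$.

The quantity $s=\det(v,w,Mw)$ is an integer linear form $s_1y+s_2z$ with coefficients $O(B^2)$. It is not identically zero, because $M$ has no rational eigenvector. Put
$$J=h\,G_b(s_2,-s_1)\ne0 .$$
If a prime divides both $q'$ and $s_1y'+s_2z'$, then $(s_2,-s_1)$ is a multiple of $(y',z')$ modulo that prime. Hence the prime divides $J$.

Let $\mathcal N$ be the set of positive integers $n$ such that every prime $p\,\|\,n$ divides $J$. Each such $n$ is a powerful number times a divisor of $J$. Therefore
$$\#(\mathcal N\cap[1,T])\lesssim T^{1/2},\qquad\sum_{n\in\mathcal N,\ n>T}\frac1n\lesssim T^{-1/2}.\tag{11}$$

Let $n$ be the largest divisor of $q'$ in $\mathcal N$. Then $q'/n$ is squarefree. Every prime $p\mid R$ with $p\nmid g$ satisfies $p^2\mid q'$ or $p\mid J$, so it does not divide $q'/n$. It follows that $R\mid g^4n$, and hence $n>\Delta^{16}$.

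*Case $n\le A^3$.* We use Huxley's bound [Hu]: a primitive cubic polynomial of discriminant $\mathfrak d\neq0$ has at most $3p^{v_p(\mathfrak d)/2}$ roots modulo any power of $p$. Apply it to $G_b(X,1)$ and $G_b(1,X)$, after removing their bounded content. The coprime pairs with $n\mid G_b(y',z')$ then lie in $\lesssim B^3$ lattices of index $n$.

Each such lattice has $O(1+A^2B/n)$ coprime pairs in the box $|y'|\le3AB$, $|z'|\le A$. Indeed, either its points in the box lie on one line through the origin, or their number is $O(A^2B/n)$. By (11), this case contributes
$$\lesssim B^3\big(A^{3/2}+A^2B\Delta^{-8}\big)\ll A^2B/\Delta^2 .$$

*Case $n>A^3$.* By (11), the number of possible values of $q'$ is $\lesssim(AB)^3A^{-3/2}$. By (2), each value arises $\lesssim1$ times. This contributes $\lesssim A^{3/2}B^3\le A^2B/\Delta^2$. ∎

So the bad lines contribute $\lesssim A^3/\Delta$ to (10).

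### 4.4. Good lines

Consider a good line on which $\lambda_b\ne0$. Then some $d=p_1p_2\in\mathcal D$ divides $q$. As $p_i>R$, we can write $q_*=q_0p_1p_2$. In particular $q_*>1$, so $s\ne0$.

Apply Lemma 7. The $t_k$ are distinct integers, $s\ll AB^2$, and $m(v_k)\gg A^3$ on the support of $W$. The error terms, including a possible term with $t_k=0$, therefore sum to
$$\lesssim1+|h|B^4/A\ll\Delta^{74}.$$

For the main term, remove $W$ by partial summation and absorb $\chi$ into $F$, whose period becomes $rR$. We have
$$Rq_0=\frac{|q|}d\ll\Delta^{270-106}=\Delta^{164},\qquad \frac R{q_0}=\frac{R^2d}{|q|}\ll\Delta^{40+106-264}\le\Delta^{-8}.$$
Use Lemma 5 with $\ell=2$, $L=2A/B=2\Delta^{86}$ and $H=\Delta^4$. The sum along the line is
$$\lesssim\Delta^{86}\big(r^{1/2}\Delta^{-4}\big)^{1/4}=r^{1/8}\Delta^{85}.$$
There are $O(\Delta^{178})$ lines, and $\Delta^{178+85}=A^3/\Delta$. This proves (10), and with it Proposition 8. ∎

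### 4.5. Deduction of Theorem 1

First let $f$ be monic. Moduli up to $x^{0.99}$ contribute $O(x^{0.99+\varepsilon})$, because $\varrho(m)\ll m^\varepsilon$. Split the remaining moduli into ranges $X/2<m\le X$ with $x^{0.99}\ll X\le x$.

The group $U_M$ consists of the units of norm one in an order of $K$. It acts freely on the nonzero integer vectors. By Dirichlet's unit theorem, it acts properly discontinuously and cocompactly on the real surface $m(v)=1$. So there is a smooth, compactly supported $\phi\ge0$ on this surface with $\sum_{\eta\in U_M}\phi(\eta v)=1$. Extend $\phi$ to the region $m(v)>0$ by homogeneity of degree zero.

By Lemma 6, the sum over $X/2<m\le X$ equals
$$\sum_M\sum_vW(v)\chi(v)\Phi_h(v),\qquad W=\phi\cdot\mathbf 1_{X/2<m(v)\le X},\qquad\chi=\mathbf 1_{m(v)\equiv a\ (r)}.$$
On the support of $W$ we have $|v|\asymp X^{1/3}$, and the gradient of $\phi$ there is $O(X^{-1/3})$. On any line, the condition $X/2<m(v)\le X$ defines $O(1)$ intervals. Thus $W$ has variation $O(1)$ along every line.

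Proposition 8 now applies with a suitable integer $\Delta\asymp X^{1/264}$, since $x^{1/2}\le A^{7/4}$ for large $x$. Summing over the ranges proves the monic case.

Now let $f$ have leading coefficient $a_0$, which we may take to be positive. The polynomial $\tilde f(T)=a_0^2f(T/a_0)$ is monic and integral, and
$$\varrho_h(m)=\frac1{a_0}\sum_{\substack{\tilde\nu\bmod a_0^2m,\ \ a_0\mid\tilde\nu\\ \tilde f(\tilde\nu)\equiv0\ (a_0^2m)}}e\Big(\frac{a_0h\tilde\nu}{a_0^2m}\Big).$$
Apply the preceding argument to $\tilde f$, with frequency $a_0h$. Take $\chi$ to detect the conditions $m(v)\equiv a_0^2a\pmod{a_0^2r}$ and $a_0\mid\nu(v)$. By (∗), for admissible $v$ these conditions depend only on $v\bmod a_0^2r$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We use the method of Chebyshev and Hooley. Fix a nonzero smooth function $\psi$ supported in $[1/2,1]$, with $0\le\psi\le1$. Put
$$c=\frac1{600},\qquad N'=N\int\psi,\qquad a_m=\sum_{n:\ m\mid f(n)}\psi(n/N).$$
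Then
$$\sum_p\sum_{j\ge1}a_{p^j}\log p=\sum_n\psi(n/N)\log|f(n)|=3N'\log N+O(N).$$

We have $a_m=N'\varrho(m)/m+O(\varrho(m))$ and $\varrho(p^j)\ll1$, and only $p^j\ll N^3$ occur. By the prime ideal theorem, the primes $p\le N$ and their powers contribute $N'\log N+O(N)$.

Hooley [H3] proved that only $o(N)$ integers $n\le N$ have $p^2\mid f(n)$ for some prime $p>N$; see also [He]. Hence
$$\sum_{p>N}a_p\log p=(2+o(1))N'\log N.\tag{12}$$

We bound the part with $p\le N^{1+c}$ by a sieve. Put
$$\Lambda_p=\sum_{j\ge0}\frac{\varrho(p^j)}{p^j},\qquad g(r)=\prod_{p\mid r}\Big(1-\frac1{\Lambda_p}\Big),\qquad C=\prod_p\Big(1-\frac1p\Big)\Lambda_p>0 .$$
The last product is taken in increasing order of $p$, and converges by the prime ideal theorem.

Let $K$ be the field generated by a root of $f$. For squarefree $r$, comparing Euler factors shows that $\sum_{r\mid m}\varrho(m)m^{-s}$ is $\zeta_K(s)$ times a Dirichlet series whose absolute sum at $s=3/4$ is $O(r^\varepsilon)$. The number of ideals of norm at most $y$ is a constant times $y$, with error $O(y^{2/3})$. Therefore
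$$\sum_{m\le y,\ r\mid m}\varrho(m)=Cg(r)y+O(r^\varepsilon y^{3/4}).\tag{13}$$

Let $N\le Y\le N^{1+c}$ and $Y<m\le2Y$. Poisson summation gives
$$a_m=\frac Nm\sum_{h\in\mathbb Z}\hat\psi\Big(\frac{hN}m\Big)\varrho_h(m).$$
The terms with $|h|>Y^{1+\varepsilon}/N$ are negligible. As a function of $m$, each coefficient has size and variation $O(N/Y)$. Using (13) for $h=0$ and Theorem 1 for $h\ne0$, we obtain
$$\sum_{Y<m\le2Y,\ r\mid m}a_m=Cg(r)N'\log2+O\big(r^{1/8}Y^{263/264+\varepsilon}\big).$$

Take $Q=N^{1/540}$. The errors for $r\le Q$ sum to $O(N^{1-\eta})$ for some $\eta>0$, because
$$\frac1{480}+\frac{601}{600}\cdot\frac{263}{264}<0.99996 .$$
The density $g$ has sieve dimension one. The linear upper bound sieve [FI, Chapter 12], with level $Q$ and sifting limit $\sqrt Q$, gives
$$\sum_{Y<p\le2Y}a_p\le(e^\gamma+o(1))\,CN'\log2\prod_{p<\sqrt Q}\Lambda_p^{-1}=(2+o(1))\frac{N'\log2}{\log Q}.$$

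Summing over at most $1+c\log N/\log2$ dyadic ranges yields
$$\sum_{N<p\le N^{1+c}}a_p\log p\le\big(1080\,c(1+c)+o(1)\big)N'\log N=(1.803+o(1))N'\log N .$$
By (12), the primes $p>N^{1+c}$ contribute at least $0.19N'\log N$ for large $N$. Each $n$ contributes at most $3\log N+O(1)$ to this total. Theorem 2 follows. ∎

## 6. Proof of Theorem 3

The exponent $1/6$ arises from balancing a spectral bound for a smoothed sum against the trivial bound on an interval of length $x^{2/3}$. We keep the spectral bound of [GSu]. We then use Kohnen's identity in the opposite direction to find cancellation in the short interval.

### 6.1. Weyl sums in short intervals

Let $Q$ be a positive definite integral binary quadratic form, and write
$$\langle v,u\rangle=Q(v+u)-Q(v)-Q(u).$$
Fix $h\neq0$. For primitive $v\in\mathbb Z^2$, choose $u\in\mathbb Z^2$ with $\det(v,u)=1$, and set
$$\Phi(v)=e\Big(\frac{h\langle v,u\rangle}{2Q(v)}\Big).$$
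This does not depend on $u$. Set $\Phi(v)=0$ if $v$ is not primitive.

**Proposition 11.** *If $0\le X'-X\ll X^{17/25}$, then*
$$\sum_{X<Q(v)\le X'}\Phi(v)\ll_{Q,h,\varepsilon}X^{33/50+\varepsilon}.$$

*Proof.* Put $\Delta=X^{1/50}$, and give the plane the Euclidean norm $|v|=\sqrt{Q(v)}$. We are summing over an annulus of radius $\Delta^{25}$ and width $O(\Delta^9)$. We must show that the sum is $\lesssim\Delta^{33}$.

*Dissection.* Cut the annulus into $\lceil\Delta^8\rceil$ equal sectors. For each piece, take orthonormal coordinates $(\xi,\eta)$ with the positive $\eta$-axis along its central ray. Then rescale by
$$(\xi,\eta)\mapsto(\Delta^{-4}\xi,\Delta^4\eta).$$
The piece now lies in a square $\mathcal S$ of side $O(\Delta^{13})$ centred at $(0,\Delta^{29})$. The lattice $\mathbb Z^2$ becomes a lattice $\Lambda$ of fixed covolume, whose shortest nonzero vector has length $\mu_1\gg\Delta^{-4}$.

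A square of side $T$ contains
$$T^2/\operatorname{covol}\Lambda+O(1+T/\mu_1)\tag{14}$$
points of $\Lambda$. So $\mathcal V=\mathcal S\cap\Lambda$ has $O(\Delta^{26})$ points.

Suppose that $\mu_1<\Delta^{-1/2}$. Before rescaling, a shortest vector $w$ then has $|w|\ll\Delta^{7/2}$, and its $\eta$-coordinate is at most $\Delta^{-9/2}$ in absolute value. A given $w\neq 0$ has this property for $O(1+\Delta^{7/2}/|w|)$ pieces. Summing over $w$, there are $O(\Delta^7)$ such pieces, and they contribute $O(\Delta^{33})$.

It remains to bound the sum over a piece with $\mu_1\ge\Delta^{-1/2}$ by $\lesssim\Delta^{25}$.

*Directions and weights.* Let $\mathcal W$ be the set of primitive vectors of $\Lambda$ in $[\Delta,2\Delta]^2$. By (14) and Möbius inversion,
$$|\mathcal W|=\frac{\Delta^2}{\zeta(2)\operatorname{covol}\Lambda}+O(\Delta^{3/2}\log\Delta)\asymp\Delta^2 .$$
For $w\in\mathcal W$, index the lines in direction $w$ by the integer $q=\det(v,w)$, computed in $\mathbb Z^2$. On $\mathcal V$ we have $|q|\asymp\Delta^{30}$, and $q$ ranges over an interval of length $O(\Delta^{14})$. Each line has $O(\Delta^{12})$ points in $\mathcal V$.

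Let $\lambda_w(v)$ be the number of primes $p\in(\Delta^{10},2\Delta^{10}]$ dividing $q$. Let $\sigma\asymp1/\log\Delta$ be the sum of the reciprocals of all primes in this range. Clearly $\lambda_w\ll1$.

Let $w'\in\mathcal W$ with $w'\ne w$. Along a line in direction $w'$, the value $\det(v,w)$ runs through an arithmetic progression with nonzero difference $\det(w',w)\ll\Delta^2$. This difference is coprime to every $p$ in our range. So $\lambda_w-\sigma$ has sum $O(\Delta^{10})$ on any segment of the line, while $\lambda_{w'}$ is constant there. Hence
$$\sum_{\mathcal V}(\lambda_w-\sigma)(\lambda_{w'}-\sigma)\ll\Delta^{24}.$$
By Lemma 4, it suffices to show that for each $w$, the sum of $\lambda_w\Phi$ over the piece is $\lesssim\Delta^{25}$.

*Bad lines.* Call a line bad if $n^2\mid q$ for some $n>\Delta$. The range $n\le\Delta^{10}$ gives
$$\ll\sum_{\Delta<n\le\Delta^{10}}\big(\Delta^{14}n^{-2}+1\big)\ll\Delta^{13}$$
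bad lines. If $n>\Delta^{10}$, then $|q|=ln^2$ with $l\ll\Delta^{10}$. For fixed $l$, these values are spaced $\gg\Delta^{15}$ apart, so each $l$ gives $O(1)$ lines. Thus the bad lines contribute $O(\Delta^{25})$.

*Good lines.* Choose $w^*\in\mathbb Z^2$ with $\det(w^*,w)=1$, and write $v=qw^*+kw$. Then $v$ is primitive exactly when $(k,q)=1$. In that case $w=tv+qu$, where $t=\det(w,u)$ satisfies $kt\equiv1\pmod q$. Pairing with $v$ gives
$$\frac{\langle v,u\rangle}{2Q(v)}=-\frac tq+\frac{\langle v,w\rangle}{2qQ(v)}.$$
Consequently
$$\Phi(v)=\mathbf 1_{(k,q)=1}\,e(-h\bar k/q)+O(\Delta^{-30}).$$

Let $q_*$ be the product of the primes $p\,\|\,q$ with $p\nmid h$, and put $R=|q|/q_*$. On a good line, $R\le|h|\Delta^3$. The main term above has the form $F(k)\mathcal K_{q_*}(a;k)$, where $(a,q_*)=1$ and $F$ has period $R$.

If $\lambda_w\neq0$ on the line, then $q_*=q_0p_1$ with $\Delta^{10}<p_1\le2\Delta^{10}$. We then have $Rq_0\ll\Delta^{20}$ and $R/q_0\ll\Delta^{-14}$. The line meets the piece in at most two intervals. Lemma 5, with $\ell=1$, $H=\Delta^2$ and $L$ a large constant times $\Delta^{12}$, bounds the sum along the line by $\lesssim\Delta^{11}$. Summing over the $O(\Delta^{14})$ lines completes the proof. ∎

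### 6.2. Kohnen's identity and Perron's formula

Write $n=h_0^2d$, where $d<0$ is a fundamental discriminant. Let $\chi_d$ be the associated genus character on forms of discriminant $dm$; it is constant on $SL_2(\mathbb Z)$-classes. For $4\mid c$ and $h\ge1$, put
$$T_h(c)=\sum_{\substack{b\bmod c\\ b^2\equiv dm\ (c)}}\chi_d\Big(\Big[\frac c4,\,b,\,\frac{b^2-dm}c\Big]\Big)\,e\Big(\frac{2hb}c\Big).$$
Kohnen's identity ([Ko, Proposition 5], in the form given in [GSu, §2]) states that
$$T_h(c)=\sum_{g\mid(h,c/4)}\Big(\frac dg\Big)\sqrt{\frac{2g}c}\;S^+\Big(m,\frac{h^2d}{g^2},\frac cg\Big).$$
Möbius inversion gives
$$\sqrt{2/c}\;S^+(m,n,c)=\sum_{g\mid(h_0,c/4)}\mu(g)\Big(\frac dg\Big)T_{h_0/g}(c/g).\tag{15}$$

The forms equivalent to $Q$ are $[Q(v),\langle v,u\rangle,Q(u)]$ with $\det(v,u)=1$. Changing $u$ changes the middle coefficient by a multiple of $2Q(v)$. Therefore
$$T_h(4a)=2\sum_Q\frac{\chi_d(Q)}{|\operatorname{Aut}Q|}\sum_{Q(v)=a}\Phi(v).$$
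Here $Q$ runs over the finitely many positive definite classes of discriminant $dm$, and $\operatorname{Aut}Q$ is the stabilizer of $Q$ in $SL_2(\mathbb Z)$.

Let $\Sigma(x)$ denote the sum in Theorem 3, and put $y=x^{17/25}$. Proposition 11, formula (15) and partial summation give
$$\Sigma(x')-\Sigma(x)\ll x^{33/50-1/2+\varepsilon}=x^{4/25+\varepsilon}\qquad(x\le x'\le x+y).\tag{16}$$

Finally, let $Z(s)=\sum_{4\mid c}S^+(m,n,c)c^{-1-s}$, which converges absolutely for $\Re s>1/2$. We use the Goldfeld–Sarnak bound in the form proved in [GSu, §§4–5]. For $m>0>n$, the function $Z$ continues holomorphically to $\Re s>0$, and
$$Z(s)\ll_{m,n,\varepsilon}(1+|\Im s|)^{1/2}\qquad(\varepsilon\le\Re s\le\tfrac12+\varepsilon).$$
Apply Perron's formula and move the contour to $\Re s=\varepsilon$. This gives
$$\frac1y\int_x^{x+y}\Sigma(x')\,dx'=\frac1{2\pi i}\int_{(\varepsilon)}Z(s)\,\frac{(x+y)^{s+1}-x^{s+1}}{y\,s(s+1)}\,ds .$$
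The kernel is $\ll x^\varepsilon\min\big(|s|^{-1},(x/y)|s|^{-2}\big)$. So the integral is
$$\ll x^\varepsilon(x/y)^{1/2}=x^{4/25+\varepsilon}.$$
Together with (16), this proves Theorem 3. ∎
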